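\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\e}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\sL}{\mathsf{L}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{The finite-size exponent of the ground state energy\\
in the Sherrington--Kirkpatrick model is larger than $2/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On the basis of replica computations and extensive simulations, the mean
ground state energy per spin of the Sherrington--Kirkpatrick model has been
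predicted to differ from the value given by the Parisi formula by an amount of
order $N^{-2/3}$. We disprove this prediction: the difference is
$O(N^{-2/3-c})$ for an absolute constant $c>0$. The main step is a cavity
argument, uniform in the temperature, which shows that along Guerra's
interpolation the overlap grows linearly on scales shorter than $N^{-1/3}$.
As an application, we improve the best known upper bound on the variance of the
ground state energy by a power of $N$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(g_{ij})$ be independent standard Gaussian variables. The
Sherrington--Kirkpatrick (SK) model without external field has Hamiltonian and
ground state energy
$$
H_N(\sigma)=\frac1{\sqrt N}\sum_{1\le i<j\le N}g_{ij}\sigma_i\sigma_j,
\qquad L_N=\max_{\sigma\in\{-1,1\}^N}H_N(\sigma).
$$
The limit $GS=\lim_N\e L_N/N$ is given by a zero temperature version of the
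Parisi formula of Guerra \cite{G} and Talagrand \cite{T1}. Formulas of this
kind were found for spherical models by Chen--Sen \cite{CS} and
Jagannath--Tobasco \cite{JT}, and then for Ising models by Auffinger--Chen
\cite{AC3}. This paper concerns the accuracy of the formula at finite $N$. We
discuss the mean of $L_N$ first and its variance second.

\subsection{The finite-size correction to the Parisi formula}

The finite-size exponent $\omega$ is defined by
$GS-\e L_N/N=N^{-\omega+o(1)}$. In the spherical SK model the ground state
energy is a multiple of the top eigenvalue of a GOE matrix, and the exponent is
$2/3$. The same value has long been predicted for the SK model itself. It
appears in the replica computations of Parisi--Ritort--Slanina \cite{PRS} and
in the finite-size theory of replica symmetry breaking of
Aspelmeier--Billoire--Marinari--Moore \cite{ABMM}, and it is supported by the
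simulations of Bouchaud--Krzakala--Martin \cite{BKM}, Boettcher \cite{Bo} and
Palassini \cite{Pa}. Recently Aronow--Lopatto \cite{AL} proved
\begin{equation}\label{AL}
cN^{-11/12}\le GS-\frac{\e L_N}{N}\le CN^{-2/3},
\end{equation}
so that the upper bound agrees with the prediction. Our main result is that the
prediction is false.

\begin{theorem}[Finite-size correction]\label{thm1}
There are constants $c_*,C>0$ such that for all $N\ge2$,
$$
0\le GS-\frac{\e L_N}{N}\le CN^{-2/3-c_*}.
$$
\end{theorem}

Let us explain where the gain comes from. Guerra's interpolation writes the
correction as an integral over $t\in[0,1]$ of a variance of the overlap. The
overlap is a nearly monotone random function of the level at which two replicas
separate. In \cite{AL}, its average over a window of levels of width $w$ is
shown to have variance at most about $1/(N(1-t)w)$, and monotonicity is used to
remove the averaging at a cost $w^2$. The best window gives
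$(N(1-t))^{-2/3}$. This bound is integrable at $t=1$. Hence a correction of
order $N^{-2/3}$ would have to be produced at times $t$ bounded away from $1$,
and at such times the overlap would have to resemble a random staircase with
steps of size $N^{-1/3}$. We show that it does not. Over a short interval of
length $\delta$, the increment $q$ of the overlap satisfies an approximate
cavity equation
\begin{equation}\label{heur}
q\approx \text{(a slowly varying factor)}\times\bigl((1-t)\delta+tq\bigr),
\end{equation}
and when $t<1$ this forces neighboring increments to be equal. The precise
statement is Proposition~\ref{reg}.

\begin{remark}
We take from \cite{AL} the idea of minimizing the interpolating functional at
each $t$, the Brascamp--Lieb estimate \eqref{BL}, and the use of quantile
windows in Lemma~\ref{cell}. We also rely on the theorem of Lopatto \cite{Lo}
that the Parisi measure is supported on an interval. The cavity method goes
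back to M\'ezard--Parisi--Virasoro \cite{MPV}. What is new is the version of it
in Section~\ref{sec:cav}, whose constants do not depend on the temperature and
which controls increments on the scale needed for \eqref{heur}.
\end{remark}

\begin{remark}
The constant $c_*$ given by the proof is small, and we do not track it.
Theorem~\ref{thm1} is an asymptotic statement and does not preclude a good fit
by $N^{-2/3}$ at the sizes that can be simulated.
\end{remark}

\noindent{\bf Open Problem.} Determine $\omega$. If it exists, it lies in
$(2/3,11/12]$ by \eqref{AL} and Theorem~\ref{thm1}. We also do not treat fixed
positive temperatures, since we use that the support of the Parisi measure
fills almost all of $[0,1]$.

\subsection{Fluctuation of the ground state energy}

In the absence of external field the variance of the ground state energy is
$o(N)$. This was proved for spherical even mixtures in \cite{CS}, where the
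question of the right order was raised, and for Ising even mixtures by
Chen--Handschy--Lerman \cite{CHL}. For the SK model the predicted order is
$N^{1/3}$. The preprint \cite{O} obtains this exponent for the free energy at
each fixed inverse temperature greater than one. At zero temperature the best
bounds are $cN^{4/15}\le\Var(L_N)\le CN^{7/15}$, from \cite{AL}.

\begin{theorem}[Variance]\label{thm2}
With $c_*$ as in Theorem~\ref{thm1}, $\Var(L_N)\le CN^{7/15-4c_*/5}$.
\end{theorem}

\subsection{Structure of the paper}

Section~\ref{sec:int} sets up the interpolation and derives the properties of
its minimizer. Section~\ref{sec:cav} contains the cavity argument.
Section~\ref{sec:pf} turns its conclusion into a bound on the interpolation
error and proves both theorems. Two lemmas of a standard nature are proved in
the appendix.

Throughout, $N$ is large, $c,C>0$ are absolute constants that may change from
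line to line, and $\sL$ stands for a factor $(\log N)^C$. We write $|\cdot|$
for Euclidean and Hilbert--Schmidt norms, $\|\cdot\|_2$ for the $L^2$ norm of a
random variable, and $\la Y\ra$, $\la Y,Y'\ra$ for quadratic variation and
covariation.

\section{The interpolation and its minimizer}\label{sec:int}

We work at inverse temperature $\beta=N$, and we use the parameters
\begin{equation}\label{par}
\lambda=N^{-1/7},\qquad \eta=N^{-9/10},\qquad \kappa=(\log N)^{-2},\qquad
b=N^{a},\qquad B=b^{K}.
\end{equation}
The constant $K$ will be chosen large, and after that $a>0$ will be chosen
small.

\subsection{Some facts about the Parisi functional}

Let $W$ be the GOE matrix with off-diagonal entries $g_{ij}/\sqrt N$ and
diagonal variance $2/N$. Put
$$
F=\frac1\beta\log\sum_\sigma e^{\beta\sigma\cdot W\sigma/2},\qquad
F(s)=\frac1s\log\e e^{sF},\qquad F(0)=\e F .
$$
Then $0\le F-L_N-\frac12\tr W\le\log2$. A \emph{profile} is a nondecreasing
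right-continuous function $\gamma:[0,1]\to[0,\beta]$ with $\gamma(1)=\beta$.
Let $u=u_\gamma$ solve
$$
\partial_ru+\tfrac12\bigl(u''+\gamma(r)u'^2\bigr)=0,\qquad
u(1,z)=\beta^{-1}\log2\cosh\beta z,
$$
where primes denote spatial derivatives. Let $dz_r=\gamma u'(r,z_r)dr+d\mathsf
B_r$, $z_0=0$, with $\mathsf B$ a Brownian motion, and set
$$
\mathcal P(\gamma)=u(0,0)-\frac12\int_0^1r\gamma(r)\,dr,\qquad
\Gamma_\gamma(r)=\e\, u'(r,z_r)^2 .
$$
Besides \eqref{AL}, we use the following known results. Their constants are
uniform in $\beta\ge2$.

\begin{itemize}
\item[(K1)] $P=\min\mathcal P$ is the limiting free energy \cite{T1}, so
$GS\le P\le GS+\beta^{-1}\log2$. The minimizer $\gamma_*$ is unique \cite{AC2}.
\item[(K2)] The support of $d\gamma_*$ is an interval $[0,q_\beta]$
\cite[Theorem 1.1]{Lo}. Therefore $\Gamma_{\gamma_*}(r)=r$ on $[0,q_\beta]$
\cite{AC1}.
\item[(K3)] $\int_0^1\gamma_*\,dr=1$, and $c_0r\le\gamma_*(r)\le Cr$ on $[0,T]$
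for some $c_0,T\in(0,1/2)$ \cite[Section 1.2, Step 4]{AL}. In particular
$\gamma_*(r)\le1/(1-r)$.
\item[(K4)] $F(s)\le N\mathcal P(\gamma)$ if $0\le s\le1$ and $\gamma(0)\ge s$
\cite{G,T2}; see also \cite[Theorem 1.1]{AL}.
\item[(K5)] Since $F$ is a convex function of Gaussian variables,
$s\mapsto F(s)$ is convex \cite{Ch}.
\end{itemize}

\begin{lemma}\label{scalar}
After decreasing $T$, the following hold.
\begin{itemize}
\item[$(i)$] $d\gamma_*/dr\ge c$ on $[0,T]$.
\item[$(ii)$] $\mathcal P(\gamma_*\vee s)\le P+Cs^5$ for $0\le s\le c$.
\item[$(iii)$] The profile $\bar\gamma(r)=\beta\wedge(\gamma_*(r)+\lambda+\lambda
r)$ satisfies $\mathcal P(\bar\gamma)\le P+C\lambda^{4/3}$.
\end{itemize}
\end{lemma}

\subsection{The interpolating system}

Fix $t\in[0,1]$ and write $\eps=1-t$. Let $\gamma$ be a profile with
$\gamma(0)\ge\lambda$, and define the measure $\nu$ by
$\gamma(r)=\lambda+\nu([0,r])$. We add two tiny fields to Guerra's scheme, one
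at the initial time and one at the level $B$. They provide the smoothing needed
in Lemma~\ref{clock}.

Let $r_B=\inf\{r:\gamma(r)\ge B\}$. Let $\gamma^\sharp$ be the function on
$[0,1+\eta]$ equal to $\gamma(r)$ on $[0,r_B)$, to $B$ on the \emph{plateau}
$[r_B,r_B+\eta)$, and to $\gamma(r-\eta)$ afterwards. Let $X$ be a Brownian
motion in $\mathbb R^N$, independent of $W$, whose coordinates have variance
$\eps(\eta+r)$ at time $r\in[0,1+\eta]$. Let $\Phi$ solve
\begin{equation}\label{PDE}
\partial_r\Phi+\frac\eps2\bigl(\tr\nabla^2\Phi+\gamma^\sharp|\nabla\Phi|^2\bigr)=0,
\qquad
\Phi(1+\eta,z)=\frac1\beta\log\sum_\sigma
e^{\beta(\sqrt t\,\sigma\cdot W\sigma/2+z\cdot\sigma)} .
\end{equation}
It is jointly convex in $(W,z)$. Write $\Phi(r)$, $x(r)$ and $A(r)$ for $\Phi$,
$\nabla\Phi$ and $\nabla^2\Phi$ at $(r,X(r))$, and put
$$
\mathcal F=\frac1\lambda\log\e e^{\lambda\Phi(0)},\qquad
\mathcal G_t(\gamma)=\mathcal F-\frac{\eps N}2\int_0^1r\gamma(r)\,dr .
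$$
Note that $\mathcal G_1(\gamma)=F(\lambda)$. By Jensen's inequality the added
fields can only increase $\mathcal F$, so $\mathcal G_0(\gamma)\ge N\mathcal
P(\gamma)\ge NP$.

\emph{Convention.} In integrals against $\nu$, and everywhere outside
Section~\ref{sec:cav}, a process at $r\in[0,1]$ is evaluated at time $r$ if
$r<r_B$ and at time $r+\eta$ if $r>r_B$. An atom of $\nu$ at $r_B$ is divided
between the two ends of the plateau according to the jumps of $\gamma^\sharp$.

Let $\Q$ be the probability law of $(W,X,\sigma)$ with density
\begin{equation}\label{dens}
\exp\Bigl(\beta\bigl(\sqrt t\,\sigma\cdot W\sigma/2+X(1+\eta)\cdot\sigma\bigr)
-\int\Phi(r)\,d\nu-\lambda\mathcal F\Bigr)
\end{equation}
relative to the Gaussian law times counting measure. From now on $\e$ and
$\Var$, when applied to the interpolating system, refer to $\Q$. Let $\mathcal
H_r$ be generated by $W$ and the path of $X$ up to time $r$. Define
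$$
Q(r)=\frac{\e|x(r)|^2}N,\qquad
\sC(r)=\mathrm{Cov}(\sigma\mid\mathcal H_r),\qquad
\sfc(r)=\frac{(\e|\sC(r)|^2)^{1/2}}{N},\qquad
\Lambda(r)=\frac{\sigma\cdot x(r)-|x(r)|^2/2}N .
$$
For a measure $\mu$ and $r\in[0,1]$ set
$$
\mathcal V(\mu)=\int\bigl(\Var\Lambda(r)+\sfc(r)^2\bigr)d\mu,\qquad
D(r)=\int_r^1(Q(s)-s)\,ds .
$$

\begin{lemma}\label{basic}
\begin{itemize}
\item[$(i)$] Under $\Q$, $dX=\eps\gamma^\sharp x\,dr+\sqrt\eps\,d\mathsf B$ for
a standard Brownian motion $\mathsf B$. Moreover $x(r)=\e(\sigma\mid\mathcal
H_r)$, $Q'=\eps\,\e\tr A^2/N$, and
\begin{equation}\label{therm}
\sfc(r)^2\le\frac{Q'(r)}{N\eps\gamma(r)^2},\qquad
\frac{\e\tr A(r)}N=\gamma(r)(1-Q(r))+\int_{(r,1]}(1-Q)\,d\nu .
\end{equation}
\item[$(ii)$] For every measure $\mu\le\nu$,
\begin{equation}\label{BL}
\Var\Bigl(\int\Lambda\,d\mu\Bigr)\le\frac1{N\eps}\int\frac{Q'}\gamma\,d\mu .
\end{equation}
\item[$(iii)$] $\displaystyle
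0\le-\partial_t\mathcal G_t(\gamma)\le N\int(Q-r)^2d\nu+N\mathcal V(\nu)
+N\eta\Bigl(B+\int(1-Q)\,d\nu\Bigr).$
\item[$(iv)$] For another profile $\gamma'=\lambda+\nu'([0,\cdot\,])$,
\begin{equation}\label{conv}
\mathcal G_t(\gamma')-\mathcal G_t(\gamma)\ge
\frac{\eps N}2\int D\,d(\nu'-\nu)-NB\eta .
\end{equation}
If $\gamma$ is strictly increasing, the first term on the right is the
derivative of $\mathcal G_t$ at $\gamma$ in the direction $\gamma'-\gamma$.
\item[$(v)$] If $\gamma'$ is $\gamma_*\vee\lambda$ or $\bar\gamma$, then
$\mathcal G_t(\gamma')\le N\mathcal P(\gamma')+CNB\eta$.
\end{itemize}
Parts $(i)$ and $(ii)$ remain true with $N-1$ spins and with any variance for
$X(0)$.
\end{lemma}

For $r<r'$ we shall use the decomposition
\begin{equation}\label{dec}
\Lambda(r')-\Lambda(r)=\frac{q(r,r')}2+\Xi(r,r'),
\end{equation}
where
$$
q(r,r')=\frac{|x(r')-x(r)|^2}N,\qquad
\Xi(r,r')=\frac{(\sigma-x(r'))\cdot(x(r')-x(r))}N .
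$$
Here $\e q=Q(r')-Q(r)$ and $\e\Xi=0$. Since $\e(\Xi^2\mid\mathcal H_{r'})\le
q|\sC(r')|/N$,
\begin{equation}\label{Xi}
\e|\Xi|\le\bigl(\e q\cdot\sfc(r')\bigr)^{1/2},\qquad
\e\Xi^2\le\|q\|_2\,\sfc(r').
\end{equation}

\subsection{The minimizer}

We minimize over measures that contain a small fixed part. Let $\nu_0$ be the
measure on $[0,1]$ with density
$$
\rho(r)=\max\Bigl\{N^{-7/10},\ \kappa\exp\Bigl(-\frac{\mathrm{dist}
(r,[2\lambda/c_0,b^{-1/2}])}{\kappa\lambda}\Bigr)\Bigr\},
$$
and let $U(t)$ be the minimum of $\mathcal G_t(\gamma)$ over the profiles with
$\nu=\nu_0+\nu_1$, $\nu_1\ge0$. It is attained by compactness. The uniform part
of $\nu_0$ will give a rough concentration estimate at every level. The other
part ensures that
\begin{equation}\label{obst}
\gamma(r)\ge c\kappa r\qquad\text{for }r\le2b^{-1/2}.
\end{equation}
By Lemma~\ref{basic}$(iii)$, $U$ is nonincreasing and $CN^2$-Lipschitz. At a
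point of differentiability, $U'(t)=\partial_t\mathcal G_t(\gamma)$ for any
minimizer $\gamma$. Also $U(0)\ge NP$ and $U(1)=F(\lambda)$. Put
$$
\mathcal E=\max\{NP-F(\lambda),\,N^{3/10}\}.
$$
By \eqref{AL} and (K1), $\mathcal E\le CN^{1/3}$. Our task is to improve this
bound. In the rest of the paper, up to the appendix, $t<1$ and $\gamma$ is a
minimizer.

\begin{lemma}\label{min}
On $\supp\nu_1$ we have $Q(r)=r$ and $Q'(r)\le1$. Moreover,
\begin{equation}\label{bias}
\int(1-Q)\,d\nu\le\frac C{\sqrt\eps},\qquad
\int_{\lambda/c_0}^T(Q-r)^2dr\le\frac{C\mathcal E}{N\eps},\qquad
\sup_r|Q(r)-r|^3\le\frac{C\lambda^{1/3}}\eps .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{basic}$(iv)$, $\nu_1$ is supported on the set where $D$ is
minimal. We have $D'=r-Q$. Since $A$ is positive definite and $X(0)$ is
nondegenerate, $Q(0)>0$, $Q(1)<1$, and $Q$ has a strictly positive jump at
$r_B$. So $0$, $1$ and $r_B$ are not minimum points. At a minimum point we
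therefore have $D'=0$ and $D''\ge0$, which is the first claim. At the first
point of $\supp\nu_1$ it gives $\e\tr A/N\le(\e\tr A^2/N)^{1/2}\le\eps^{-1/2}$.
The first inequality in \eqref{bias} follows from \eqref{therm}, because
$\nu_0$ has mass at most one.

Let $\bar D=D-\min D\in[0,1]$. Since $Q$ is nondecreasing,
$D(s)\le D(r)+D'(r)(s-r)+(s-r)^2/2$. Taking $s=Q(r)$ gives
$(Q-r)^2\le2\bar D$. If $\gamma'$ is $\gamma_*\vee\lambda$ or $\bar\gamma$,
then Lemma~\ref{basic}$(iv),(v)$ and $U(t)\ge F(\lambda)$ yield
\begin{equation}\label{test}
\int\bar D\,d\nu'\le\int\bar D\,d\nu_0
+\frac C\eps\Bigl(\frac{\mathcal E}N+\mathcal P(\gamma')-P\Bigr).
\end{equation}
Here $\int\bar D\,d\nu_0\le\kappa\int_{\lambda/c_0}^T\bar D\,dr+N^{-7/10}$. For
$\gamma'=\gamma_*\vee\lambda$, the measure $\nu'$ has density at least $c$ on
$[\lambda/c_0,T]$, and $N\lambda^5\le\mathcal E$. This proves the second
inequality. For $\gamma'=\bar\gamma$, the density is at least $\lambda$ on
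$[0,1-2/\beta]$. So \eqref{test} gives $\int_0^1(Q-r)^2dr\le
C\lambda^{1/3}/\eps$. The last inequality follows, since $Q$ is nondecreasing
with values in $[0,1]$.
\end{proof}

\section{Proof of the linear growth of the overlap}\label{sec:cav}

In this section $\eps\ge1/b$. Set
$$
r_-=\inf\{r:\gamma(r)\ge1/b\},\qquad r_+=\inf\{r:\gamma(r)\ge b\},\qquad
\delta=b^{-6}N^{-1/3}.
$$

\begin{proposition}\label{reg}
The constants $K$ and $a$ can be chosen so that the following holds. If
$r_+-r_->4/b$, there is an arithmetic progression $(r_j)\subset[r_-,r_+-1/b]$
of step $\delta$, whose steps cover $[r_-+1/b,r_+-2/b]$, such that
$q_j=q(r_j,r_{j+1})$ satisfies
$$
\sum_j\Bigl(\e|q_j-\delta|+\bigl(\e q_j\cdot\sfc(r_{j+1})\bigr)^{1/2}\Bigr)
\le b^{-10}.
$$
\end{proposition}

The plan is as follows. In Subsection 3.1 we define the cavity field $y$ of the
last spin as half the difference of the free energies obtained by freezing this
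spin at $\pm1$. In Subsection 3.2 we show that the martingale part of $y$ is
close to a conditionally Gaussian process whose increments have variance
$\eps\delta+tq_j$. In Subsection 3.3 we show that the magnetization of the last
spin is close to a smooth function of $y$. Subsection 3.4 combines these facts
with the symmetry between sites.

Here all processes are indexed by the true time $r\in[0,1+\eta]$, and we write
$\gamma$ for $\gamma^\sharp$. A number is \emph{negligible} if it is at most
$B^CN^{-c}$ in absolute value, with $c,C$ independent of $K$ and $a$. A random
variable is negligible if it exceeds some negligible number with negligible
probability. We write $\approx$ when a difference is negligible. Only finitely
many such estimates occur, so once $K$ is fixed we can take $a$ so small that
all of them are below $B^{-10}$.

\subsection{The frozen systems}

Let $\Phi^\pm$ solve \eqref{PDE} with the sum restricted to $\sigma_N=\pm1$.
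Define $\mathcal F^\pm$, $x^\pm$, $\Q^\pm$, $\e^\pm$, $Q^\pm$, $\Lambda^\pm$
and $q^\pm$ from $\Phi^\pm$ as before. Put
$$
y=\frac{\Phi^+-\Phi^-}2,\qquad \Theta=\Phi-\frac{\Phi^++\Phi^-}2 .
$$
We have $\Phi^\pm\le\Phi\le\gamma^{-1}\log(e^{\gamma\Phi^+}+e^{\gamma\Phi^-})$
at each time. For step profiles this follows by backward induction: on each
step $e^{\gamma\Phi}$ and $e^{\gamma\Phi^\pm}$ solve the same linear equation,
and the upper bound increases when $\gamma$ decreases. The general case follows
by approximation. Therefore
\begin{equation}\label{sand}
0\le\Theta(r)-|y(r)|\le\frac{\log2}{\gamma(r)},\qquad
0\le\mathcal F-\mathcal F^+\le\frac{\log2}\lambda .
\end{equation}
By \eqref{dens} and $\Phi\ge\Phi^+$, the conditional law
$\Q_+=\Q(\,\cdot\mid\sigma_N=1)$ satisfies
\begin{equation}\label{dom}
\Q_+\le2\Q\qquad\text{and}\qquad\Q_+\le2\Q^+ .
\end{equation}
A variable that is invariant under the gauge symmetry flipping the last spin
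has the same law under $\Q$ and $\Q_+$. So \eqref{dom} transfers estimates from
$\Q^+$ to $\Q$ with no dependence on $\beta$.

If $\Psi,\Psi'$ solve the equation in \eqref{PDE} and $X$ has drift
$\eps\gamma\nabla\Psi$, It\^o's formula gives
\begin{equation}\label{ito}
d(\Psi-\Psi')=\frac\gamma2\,d\la\Psi-\Psi'\ra+d(\text{martingale}).
\end{equation}
Apply this to $\Phi^+$ and $\Phi$. Since $\Phi\ge\Phi^+$, and
$\e^+(\Phi-\Phi^+)(0)\le\mathcal F-\mathcal F^+$ by Jensen's inequality,
\begin{equation}\label{xx}
\e^+\int_0^{1+\eta}\eps\gamma|x-x^+|^2dr\le\frac2\lambda .
\end{equation}

We next describe $\Q^+$. Write $X=(X',X_N)$ and $w=\sqrt t\,(W_{Nj})_{j<N}$,
and let $Y=X'+w$. Up to a common additive term that does not involve $X$ or
$w$,
$$
\Phi^+=\Phi^\circ(r,Y)+X_N,\qquad\Phi^-=\Phi^\circ(r,Y-2w)-X_N,
$$
where $\Phi^\circ$ is the solution for the first $N-1$ spins. Call the pair
formed by $Y$ and the corresponding minor of $W$ the \emph{bulk}. Under $\Q^+$
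it is an interpolating system with $N-1$ spins and initial variance
$v_0=\eps\eta+t/N$. Write
$$
w=\alpha Y(0)+\hat w,\qquad\alpha=\frac t{Nv_0}\le bN^{-1/10}.
$$
The density of $\Q^+$ does not involve $\hat w$. Hence under $\Q^+$ the bulk,
$\hat w$ and $X_N$ are independent, $\hat w$ is centered Gaussian with
covariance $(1-\alpha)tN^{-1}I$, and $dX_N=\eps\gamma\,dr+\sqrt\eps\,d\mathsf
B_N$. We regard $\hat w$ as a vector in $\mathbb R^N$ with last coordinate
zero.

\begin{lemma}\label{coarse}
Uniformly in $r\le r'$, the numbers $\e|\Lambda(r)-r/2|$ and
$\e|x(r)\cdot x(r')/N-r|$ are negligible. The same holds for $\Lambda^+$ and
$x^+$ under $\Q^+$.
\end{lemma}

\begin{proof}
Let $\Lambda_I,\Lambda^+_I$ be the averages over an interval $I$ of length
$N^{-1/20}$, with the plateau removed. Apply \eqref{BL} to the uniform part of
$\nu_0$. The variance of $\Lambda_I$ under $\Q$, and that of $\Lambda_I^+$
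under $\Q^+$, are at most $CN^{-1/5}/(\eps\lambda)$, which is negligible. By
\eqref{xx}, $\e^+|\Lambda_I-\Lambda_I^+|$ is negligible. Comparing the two
variables under $\Q_+$ by \eqref{dom} gives
$\e\Lambda_I\approx\e^+\Lambda_I^+$. Now $\e\Lambda=Q/2$, $Q(r)\approx r$ by
\eqref{bias}, and $Q^+$ is nondecreasing with values in $[0,1]$. So
$Q^+(r)\approx r$ for all $r$.

The rest is the same for both systems. Since
$\e|\Lambda(r')-\Lambda(r)|\le2(Q(r')-Q(r))^{1/2}$, we have
$\Lambda(r)\approx r/2$ in $L^1$. Finally
$|x(r)|^2/N=2\e(\Lambda(r)\mid\mathcal H_r)$ and
$x(r)\cdot x(r')/N=\e(\Lambda(r)\mid\mathcal H_{r'})+|x(r)|^2/(2N)$.
\end{proof}

\subsection{The cavity field}

By \eqref{ito}, under $\Q^+$ there is a martingale $M$ such that
\begin{equation}\label{dy}
dy=\gamma\,d\la y\ra+dM .
\end{equation}
We compare $M$ with the $\Q^+$-martingale
$$
G=\sqrt\eps\,\mathsf B_N+\hat w\cdot x^+ ,
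$$
which is a centered Gaussian process given the bulk. By \eqref{dy}, the mean of
$y$ determines the mean quadratic variation of $M$. We compute this mean and
find that $G$ already accounts for all of it.

\begin{lemma}\label{clock}
There are deterministic $s_-\in[r_-,r_-+\eta]$ and $s_+\in[r_B,r_B+\eta)$ with
the following property. Let $\tau(r)=s_-+\la y\ra_r-\la y\ra_{s_-}$. Then
$\e^+[\la M-G\ra_{s_+}-\la M-G\ra_{s_-}]$ is negligible, and
$\sup_{r\in[s_-,s_+]}|\tau(r)-r|$ is negligible under both $\Q^+$ and $\Q$.
\end{lemma}

\begin{proof}
{\bf Step I: the mean of $y$.} Let $r<r_B+\eta$, so that $\gamma(r)\le B$. For
$\varrho\in[1-2\alpha,1]$, let $Y^\varrho$ be the path with the increments of
$Y$ and initial value $\varrho Y(0)-\sqrt{(1-\varrho^2)v_0}\,\zeta$. Here
$\zeta$ is a standard Gaussian vector, independent of the bulk, with
$\hat w=\sqrt{(1-\alpha)t/N}\,\zeta$. Then $Y^{1-2\alpha}=Y-2w$. Put
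$$
d_\varrho(r)=\Phi^\circ(r,Y)-\Phi^\circ(r,Y^\varrho),\qquad
x^\varrho(r)=\nabla\Phi^\circ(r,Y^\varrho).
$$
Thus $y=X_N+d_{1-2\alpha}/2$, and $x^1$, $x^{1-2\alpha}$ are the first $N-1$
coordinates of $x^+$, $x^-$.

The density of the bulk up to time $r$ is proportional to
$\exp(\gamma(r)\Phi^\circ(r)-\int_{[0,r]}\Phi^\circ d\nu)$. The gradient of its
logarithm with respect to $Y(0)$, at fixed increments, is
$$
S(r)=\gamma(r)x^1(r)-\int_{[0,r]}x^1\,d\nu,\qquad|S(r)|\le2B\sqrt N .
$$
Gaussian interpolation in the correlation $\varrho$ gives
\begin{equation}\label{mean}
\e^+d_\varrho(r)=v_0\int_\varrho^1\e^+\bigl[S(r)\cdot x^{\varrho'}(r)\bigr]d\varrho' .
\end{equation}
Since $2\alpha v_0=2t/N$, we get $|\e^+d_\varrho(r)|\le4B$. Then \eqref{ito},
applied to $\Phi^\circ$ and its translate, yields
$$
\e^+\int_0^{r_B+\eta}\eps\gamma|x^1-x^\varrho|^2dr\le16B .
$$
Call a time $r$ \emph{good} if $\e^+|x^1(r)-x^\varrho(r)|^2\le100Bb^2/\eta$,
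both for $\varrho=1-2\alpha$ and on average over $\varrho$. Every subinterval
of $[r_-,r_B+\eta)$ of length $\eta$ contains a good time. Choose $s_\pm$ good.
At a good time, replacing $x^{\varrho'}$ by $x^1$ in \eqref{mean} costs at most
$B^C(N\eta)^{-1/2}$, which is negligible. The martingale property gives
$\e^+[S(r)\cdot x^1(r)]/N\approx\lambda Q^+(0)+\int_0^r\gamma\,dQ^+$. With
\eqref{dy} and $Q^+(r)\approx r$, we obtain
\begin{equation}\label{budget}
\e^+\int_{s_-}^{s_+}\gamma\,d\la y\ra
\approx\int_{s_-}^{s_+}\gamma\,(\eps\,dr+t\,dQ^+)
\approx\int_{s_-}^{s_+}\gamma\,dr .
\end{equation}

{\bf Step II: comparison with $G$.} Partition $[s_-,s_+]$ at good times $s_i$
into intervals of lengths $h_i\in[h,3h]$, where $h=N^{-c_1}$. Take $c_1>0$ less
than one tenth of each exponent $c$ obtained so far, so that the previous
errors remain negligible after division by $h^3$. Denote increments over these
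intervals by $\Delta_i$. Given the bulk, the covariance of $\Delta_iG$ and
$\Delta_{i'}G$ is
$\eps h_i1_{i=i'}+(1-\alpha)t\,\Delta_ix^+\cdot\Delta_{i'}x^+/N$. By
Lemma~\ref{coarse} this is $h_i1_{i=i'}$, up to a bounded error whose $L^1$
norm is $h^3$ times a negligible number. In particular
$\sum_i\e^+(\Delta_iG)^4\le Ch$.

Let $\varphi_i$ be $\Delta_iG$ clipped to $[-h^{1/4},h^{1/4}]$. Then
$\sum_i\e^+(\varphi_i-\Delta_iG)^2\le C\sqrt h$, and $\varphi_i$ is centered
given the bulk. The gradient of $y-G$ in $\hat w$ is $x^{1-2\alpha}-x^1$. By
the Gaussian Poincar\'e inequality, $\Delta_iy-\Delta_iG$ differs from a
function of the bulk by at most $B^C(N\eta)^{-1/2}$ in $L^2$. Also, by
\eqref{dy} and \eqref{budget},
$\sum_i\e^+|\varphi_i(\Delta_iy-\Delta_iM)|\le CBh^{1/4}$. It follows that
$$
\sum_i\bigl|\e^+\varphi_i\Delta_iM-h_i\bigr|
+\sum_i\bigl|\e^+\varphi_i^2-h_i\bigr|\approx0 .
$$
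Hence, up to a negligible error,
$$
\sum_i\gamma(s_i)\,\e^+(\Delta_iM-\varphi_i)^2
=\sum_i\gamma(s_i)\bigl(\e^+\Delta_i\la y\ra-h_i\bigr)
\le\e^+\int_{s_-}^{s_+}\gamma\,d\la y\ra-\int_{s_-}^{s_+}\gamma\,dr+3Bh .
$$
The right side is negligible by \eqref{budget}. Since $\gamma(s_i)\ge1/b$, the
sum $\sum_i\e^+(\Delta_iM-\Delta_iG)^2$ is negligible. This is the first claim.

{\bf Step III: the clock.} The sums $\sum_{i<k}((\Delta_iG)^2-\Delta_i\la
G\ra)$ form a martingale, with variance at most $Ch$ by the
Burkholder--Davis--Gundy inequality. By the covariance computation above,
$\sum_{i<k}(\Delta_iG)^2=s_k-s_-+O(\sqrt h)$ in $L^1$. Since $\la G\ra$ is
monotone, a union bound over a subgrid of mesh about $h^{1/4}$ shows that
$\la G\ra_r-\la G\ra_{s_-}\approx r-s_-$ uniformly in $r$. The first claim and
the Kunita--Watanabe inequality give the same for $\la M\ra=\la y\ra$. Finally,
$\la y\ra$ is invariant under flipping the last spin, so \eqref{dom} applies.
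\end{proof}

\subsection{The magnetization of the last spin}

By Lemma~\ref{clock} there is a negligible $\epsilon_0>0$ such that
$$
\mathfrak t=s_+\wedge\inf\{r\ge s_-:|\tau(r)-r|\ge\epsilon_0\}
$$
equals $s_+$ outside an event of negligible probability, under $\Q$ and under
$\Q^+$. Let $\tilde\gamma(s)=\gamma(s)$ for $s<r_B$ and $\tilde\gamma(s)=B$ for
$s\ge r_B$. Let $f$ solve
$$
\partial_sf+\tfrac12\bigl(f''+\tilde\gamma(s)(f'^2-1)\bigr)=0,\qquad
f(s,z)=B^{-1}\log2\cosh Bz\quad\text{for }s\ge r_B .
$$
Up to a function of $s$, this is the Parisi equation at inverse temperature
$B$. So $|f'|\le1$, $0\le f''\le B$ and $|\partial_sf|\le B$. As in
\eqref{sand}, $0\le f(s,z)-|z|\le\log2/\tilde\gamma(s)$. Since
$\tilde\gamma\le b$ before $r_+$, interior parabolic regularity gives
\begin{equation}\label{freg}
|f''|+|f'''|+|\partial_sf'|\le b^C\qquad\text{for }s\le r_+-1/(2b).
\end{equation}

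\begin{lemma}\label{mag}
Let $Z(r)=\Theta(r)-f(\tau(r),y(r))$. Then
$$
\eps\,\e\int_{s_-}^{\mathfrak t}\bigl(x_N(r)-f'(\tau(r),y(r))\bigr)^2dr
\le\e\int_{s_-}^{\mathfrak t}d\la Z\ra\le\frac{Cb}B .
$$
\end{lemma}

\begin{proof}
The coefficient of $d\mathsf B_N$ in $dZ$ is $\sqrt\eps(x_N-f')$, which gives
the first inequality. Apply \eqref{ito} under $\Q$ to
$\Phi-\Phi^\pm=\Theta\mp y$. Modulo martingales,
\begin{equation}\label{dyQ}
d\Theta=\frac\gamma2\bigl(d\la\Theta\ra+d\la y\ra\bigr),\qquad
dy=\gamma\,d\la\Theta,y\ra=\gamma\bigl(d\la Z,y\ra+f'd\tau\bigr).
\end{equation}
It\^o's formula and the equation for $f$ now give, for a martingale $M^Z$,
\begin{equation}\label{dZ}
dZ=\frac\gamma2\,d\la Z\ra+dM^Z+dR,\qquad
dR=\tfrac12\bigl(\gamma(r)-\tilde\gamma(\tau(r))\bigr)(1-f'^2)\,d\tau .
\end{equation}
For each level $v\in(0,B)$, the set of $r\le\mathfrak t$ at which exactly one
of $\gamma(r)$ and $\tilde\gamma(\tau(r))$ exceeds $v$ has $d\tau$-measure at
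most $2\epsilon_0$. So $R$ has total variation at most $B\epsilon_0$ up to
$\mathfrak t$. For $s_-\le r\le\mathfrak t$, the bounds on $\Theta$ and $f$
give
\begin{equation}\label{Zb}
-\frac{\log2}{\gamma(r)}-B\epsilon_0\le Z(r)\le\frac{\log2}{\gamma(r)} .
\end{equation}
In particular $|Z|\le b$, and $|Z(\mathfrak t)|\le1/B$ when $\mathfrak t=s_+$.

It remains to bound $\e Z(s_-)$ from below. Consider the exponential local
martingale
$$
\exp\Bigl(-\int_{s_-}^r\gamma\,dM^Z-\frac12\int_{s_-}^r\gamma^2d\la Z\ra\Bigr)
=\exp\Bigl(\gamma(s_-)Z(s_-)-\gamma(r)Z(r)+\int_{(s_-,r]}Z\,d\gamma
+\int_{s_-}^r\gamma\,dR\Bigr),
$$
stopped at $\mathfrak t$. By \eqref{Zb} and
$\int_{(s_-,s_+]}d\gamma/\gamma\le\log(Bb)$, it is at most $CBb$. So it defines
a probability $\tilde\Q\le CBb\,\Q$ that agrees with $\Q$ on $\mathcal
H_{s_-}$. Under $\tilde\Q$ the first term in \eqref{dZ} changes sign, so $Z-R$
is a supermartingale. Therefore
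$$
\e Z(s_-)\ge\e_{\tilde\Q}Z(\mathfrak t)-B\epsilon_0
\ge-\frac1B-CBb^2\,\Q(\mathfrak t<s_+)-B\epsilon_0\ge-\frac2B .
$$
Taking $\Q$-expectations in \eqref{dZ} gives
$\e\int_{s_-}^{\mathfrak t}\gamma\,d\la Z\ra\le C/B$, and $\gamma\ge1/b$ on
this interval.
\end{proof}

\subsection{Proof of Proposition \ref{reg}}

{\bf Step I: the grid.} Let $h$ be a multiple of $\delta$ in
$[B^{-1/2},2B^{-1/2}]$. Starting from a point of $[s_-,s_-+h]$, lay down as
many consecutive \emph{blocks} of length $h$ as fit before $r_+-1/b$, and
divide each block into steps $[r_j,r_{j+1}]$ of length $\delta$. Write
$\Delta_j$ for the increment over a step. By averaging over the starting point,
and using \eqref{xx} and Lemma~\ref{mag}, we can choose it so that
\begin{gather}
\sum_j\bigl(Q'(r_j)+(Q^+)'(r_j)\bigr)\le\frac C\delta,\qquad
\sum_j\e^+|x(r_j)-x^+(r_j)|^2\le\frac{Cb^2}{\lambda\delta},\label{grid1}\\
\sum_{s}\e\,1_{s\le\mathfrak t}\bigl(x_N(s)-f'(\tau(s),y(s))\bigr)^2
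\le\frac{Cb^2}{Bh},\label{grid2}
\end{gather}
where $s$ runs over the endpoints of the blocks. By \eqref{therm},
\eqref{grid1} and $\sum_j\e q_j\le1$,
\begin{equation}\label{cross}
\sum_j\bigl(\e q_j\cdot\sfc(r_{j+1})\bigr)^{1/2}
\le\Bigl(\sum_j\sfc(r_{j+1})\Bigr)^{1/2}\le b^C(\delta\sqrt N)^{-1/2},
\end{equation}
which is negligible. So it suffices to bound $\sum_j\e|q_j-\delta|$. By
\eqref{dec}, \eqref{Xi}, \eqref{cross} and Lemma~\ref{coarse}, for each block
$I$,
\begin{equation}\label{blocksum}
\e\Bigl|\sum_{j\in I}(q_j-\delta)\Bigr|\approx0 .
\end{equation}

{\bf Step II: linearization.} For a block $I=[s,s+h]$ put
$\theta_I=f''(\tau(s),y(s))$, and write $\theta_j=\theta_I$ for $j\in I$. In
this step all processes are stopped at $\mathfrak t$. We claim that
\begin{equation}\label{lin}
\e\sum_j(\Delta_jx_N-\theta_j\Delta_jy)^2\le b^CB^{-1/2}.
\end{equation}
Let $M'$ be the martingale part of $y$ under $\Q$. Its quadratic variation on
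$I$ is at most $2h$, so its increment $\Delta_IM'$ has fourth moment at most
$Ch^2$. By \eqref{dyQ}, the total variation $V_I$ of the drift of $y$ on $I$
satisfies $V_I^2\le Cb^2(h^2+h\Delta_I\la Z\ra)$. By \eqref{freg} and Taylor's
formula,
$$
\bigl|\Delta_If'(\tau,y)-\theta_I\Delta_IM'\bigr|
\le b^C\bigl(h+V_I+(\Delta_IM')^2\bigr).
$$
Together with \eqref{grid2} and Lemma~\ref{mag}, this gives
$$
\sum_I\e(\Delta_Ix_N-\theta_I\Delta_IM')^2\le b^C\Bigl(h+\frac1{Bh}\Bigr).
$$
On each block, $x_N-\theta_IM'$ is a martingale. By orthogonality of its
increments, the same bound holds with blocks replaced by steps. Replacing $M'$
by $y$ costs at most $b^C\sum_I\e V_I^2\le b^Ch$. This proves \eqref{lin}.

{\bf Step III: a law of large numbers.} In this step we work under $\Q^+$.
Lemma~\ref{clock} and \eqref{dy} give
\begin{equation}\label{yG}
\sum_j(\Delta_jy-\Delta_jG)^2\approx0,
\end{equation}
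because the drift contributes at most $CB^2(\delta+\epsilon_0)$ when
$\mathfrak t=s_+$. Put
$$
v_j=\eps\delta+tq_j,\qquad
\psi_j=\max\bigl\{-1,\min\{1,B(q_j-\delta)/\delta\}\bigr\},
$$
and define $v_j^+,\psi_j^+$ in the same way from $q_j^+$. The latter are
functions of the bulk. We claim that on each block
\begin{equation}\label{lln}
\sum_{j\in I}(\Delta_jG)^2\approx\sum_{j\in I}v_j,\qquad
\sum_{j\in I}\psi_j(\Delta_jG)^2\approx\sum_{j\in I}\psi_jv_j .
\end{equation}

First consider \eqref{lln} with $v_j^+,\psi_j^+$ in place of $v_j,\psi_j$.
Given the bulk, the left sides have the stated means up to a negligible error,
and their variances are at most
$$
C\delta+\frac C{N^2}\sum_{j,j'}(\Delta_jx^+\cdot\Delta_{j'}x^+)^2 .
$$
For the diagonal terms, group the steps into intervals $I'$ of length about
$N^{-c_1}$, as in Lemma~\ref{clock}. Burkholder's inequality for martingales in
Euclidean space and Lemma~\ref{coarse} give
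$\e^+\sum_j(q_j^+)^2\le CN^{-2}\sum_{I'}\e^+|\Delta_{I'}x^+|^4\approx0$. For
fixed $j$, orthogonality shows that the terms with $j'>j$ have total
expectation at most $\e^+\Xi^+(r_j,r_{j+1})^2$. By \eqref{Xi}, \eqref{therm},
\eqref{grid1} and $\|q_j^+\|_2^2\le4\e^+q_j^+$, the sum of these over $j$ is at
most $b^C(N\delta)^{-1/2}$. So the variances are negligible.

Next, \eqref{grid1} and the Cauchy--Schwarz inequality give
$\e^+\sum_j|q_j-q_j^+|\le Cb(N\lambda\delta)^{-1/2}\approx0$. Moreover
$$
|\psi_j-\psi_j^+|\,v_j^+\le CB|q_j-q_j^+| .
$$
This is clear if $q_j^+\le4\delta$. Otherwise $\psi_j^+=1$, and the left side
vanishes unless $q_j<2\delta$. Finally, $(\Delta_jG)^2\le v_j^+\log^2N$ for all
$j$ outside an event of negligible probability. So we may remove the
superscripts, and \eqref{lln} follows.

{\bf Step IV: symmetry between sites.} For $j\in I$ define
$$
\xi_j=\psi_j-\bar\psi_I,\qquad
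\bar\psi_I=\frac{\sum_{j\in I}\psi_jv_j}{\sum_{j\in I}v_j}.
$$
Then $|\xi_j|\le2$ and $\sum_{j\in I}\xi_jv_j=0$. Since $\theta_j$ is constant
on blocks, \eqref{lln} shows that $\sum_j\xi_j\theta_j^2(\Delta_jG)^2\approx0$
under $\Q^+$. Let $\mathcal X=\sum_j\xi_j(\Delta_jx_N)^2$. As $x_N$ is a
bounded $\Q$-martingale, $\sum_j(\Delta_jx_N)^2$ is bounded in $L^2(\Q)$. By
\eqref{dom}, the estimates \eqref{lin}, \eqref{yG} and \eqref{lln} are all
available under $\Q_+$. By the Markov and Cauchy--Schwarz inequalities, they
give $|\mathcal X|\le b^CB^{-1/16}$ with $\Q_+$-probability at least
$1-CB^{-1/4}$. The variable $\mathcal X$ is bounded in $L^2$ and is invariant
under flipping the last spin. Hence $|\e\mathcal X|\le b^CB^{-1/16}$.

The $\xi_j$ are invariant under permutations of the sites, so $\e\mathcal
X=\e\sum_j\xi_jq_j$. Since $q_j=v_j+\eps(q_j-\delta)$,
$$
\e\mathcal X=\eps\,\e\sum_j\xi_j(q_j-\delta)
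\approx\eps\,\e\sum_j\psi_j(q_j-\delta),
$$
where we used \eqref{blocksum}. Finally,
$|q_j-\delta|\le\psi_j(q_j-\delta)+\delta/B$ and $\eps\ge1/b$. We conclude that
$\sum_j\e|q_j-\delta|\le b^CB^{-1/16}$, with $C$ independent of $K$. Choosing
$K$ large and then $a$ small completes the proof. \qed

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec:pf}

We now bound the right side of Lemma~\ref{basic}$(iii)$ for $\eps\ge N^{-2}$.
Subsection 4.1 gives a variance bound on a small cell. Subsection 4.2 applies
it to $\nu_1$ and $\nu_0$, and Subsection 4.3 integrates over $t$.

\subsection{From averages to single levels}

Write $\mathring\Lambda=\Lambda-\e\Lambda$ and $d(r)=\|\mathring\Lambda(r)\|_2$.
For $r<r'$ let $J(r,r')=\mathring\Lambda(r')-\mathring\Lambda(r)$ and
$\Delta Q=Q(r')-Q(r)$. By \eqref{dec} and \eqref{Xi},
$\|q\|_2\le C(\Delta Q+d(r)+d(r')+\sfc(r'))$. Also $J\ge-\Delta Q/2+\Xi$, so
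the negative part of $J$ satisfies
$J_-^2\le\Delta Q\min(\Delta Q,|J|)+4\Xi^2$. Therefore
\begin{equation}\label{Jm}
\e J_-^2\le\Delta Q\,\min(\Delta Q,\e|J|)
+C\sfc(r')\bigl(\Delta Q+d(r)+d(r')+\sfc(r')\bigr).
\end{equation}
If $\mathrm{Av}^+$ and $\mathrm{Av}^-$ are any averages over $r'\ge r$ and over
$r'\le r$, then
\begin{equation}\label{sw}
\mathrm{Av}^-\mathring\Lambda-\mathrm{Av}^-J_-(\cdot,r)\le\mathring\Lambda(r)
\le\mathrm{Av}^+\mathring\Lambda+\mathrm{Av}^+J_-(r,\cdot).
\end{equation}

\begin{lemma}\label{cell}
Let $\mu\le\nu_1$ have mass $m$ and be supported in an interval of length
$\ell$ on which $\gamma\ge u$. Suppose that
$\min(\ell,\e|J(r,r')|)\le\chi$ for all $r<r'$ in $\supp\mu$. Then, with
$\varsigma=1/(u\sqrt{N\eps})$,
$$
\mathcal V(\mu)\le C\Bigl(\frac{\log N}{N\eps u}
+m\bigl(\ell\chi+\ell\varsigma+\varsigma^2\bigr)+N^{-3}\Bigr).
$$
\end{lemma}

\begin{proof}
On $\supp\mu$ we have $\Delta Q\le\ell$, $Q'\le1$ and $\sfc\le\varsigma$, by
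Lemma~\ref{min} and \eqref{therm}. Parametrize $\mu$ by its quantile
$s\in(0,m)$, and use \eqref{sw} with the averages over $(s,m)$ and $(0,s)$.
Then \eqref{BL} and \eqref{Jm} give
$$
d(s)^2\le\frac C{N\eps u\min(s,m-s)}+C\ell\chi
+C\varsigma\bigl(\ell+\varsigma+d(s)+\mathrm{Av}^+d+\mathrm{Av}^-d\bigr).
$$
Integrate in $s$, using $d\le2$ where $\min(s,m-s)\le N^{-3}$. By Hardy's
inequality the two averaging operators are bounded on $L^2(0,m)$. So the terms
containing $d$ on the right contribute at most
$\frac12\int d^2ds+Cm\varsigma^2$, and the lemma follows.
\end{proof}

\subsection{Control of the interpolation error}

\begin{lemma}\label{nu1}
We have
$$
N\mathcal V(\nu_1)\le\frac{\sL}{\eps\lambda}+\sL N^{1/3}\eps^{-2/3}\times
\begin{cases}b^{-1/6},&\eps\ge1/b,\\ b^{1/6},&\eps<1/b.\end{cases}
$$
\end{lemma}

\begin{proof}
For $u=\lambda,2\lambda,4\lambda,\dots$, call \emph{band $u$} the part of
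$\nu_1$ lying between the levels $u$ and $2u$ of $\gamma$, dividing atoms where
necessary. There are $O(\log N)$ bands. Band $u$ has mass at most $u$, and
$\gamma\ge u$ on its support. Its restriction to an interval of length $\ell$
can be cut into $2k$ cells of mass at most $u/k$ and length at most $\ell/k$.
Apply Lemma~\ref{cell} with $\chi=\ell/k$ and
$k=\lceil(N\eps u^2\ell^2)^{1/3}\rceil$. The contribution of this restriction
to $N\mathcal V(\nu_1)$ is at most
\begin{equation}\label{crude}
\sL\Bigl(N^{1/3}\eps^{-2/3}u^{-1/3}\ell^{2/3}+\frac1{\eps\lambda}\Bigr).
\end{equation}
If $u\le c\kappa b^{-1/2}$, then by \eqref{obst} the whole band lies in
$[0,Cu/\kappa]$, and $u^{-1/3}\ell^{2/3}\le\sL b^{-1/6}$. For all other bands
$u^{-1/3}\le\sL b^{1/6}$. This proves the lemma for $\eps<1/b$.

Now let $\eps\ge1/b$. The bound \eqref{crude} is also sufficient for the bands
with $u\ge b/2$. The remaining bands lie in $[r_-,r_+]$, and \eqref{crude} is
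sufficient for their parts within $2/b$ of $r_-$ or $r_+$. If anything is left,
it has mass at most $b$, lies in $[r_-+1/b,r_+-2/b]$, and
Proposition~\ref{reg} applies. Cut it into $O(b/h)$ cells of mass and length at
most $h=b^4N^{-1/3}$, supported in intervals with disjoint interiors.

Let $e_j$ be the $j$th summand in Proposition~\ref{reg}. By \eqref{dec} and
\eqref{Xi}, $\e|J(r_j,r_{j+1})|\le e_j$, and $\e|J(r,r_{j+1})|\le\delta+e_j$
for $r\in[r_j,r_{j+1}]$. Since $J$ is additive, in each cell we may take
$\chi=C(\delta+\sum e_j)$, the sum being over the steps that meet the cell. The
cells meeting a given step have total length at most $3h$. So Lemma~\ref{cell},
with $u=1/b$, bounds the total contribution to $\mathcal V(\nu_1)$ by
$$
C\Bigl(\frac{b^3\log N}{Nh}+h\delta+h^2\sum_je_j\Bigr)+b^CN^{-5/6}
\le\sL b^{-1}N^{-2/3},
$$
if $a$ is small enough.
\end{proof}

\begin{lemma}\label{nu0}
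$\displaystyle N\int(Q-r)^2d\nu_0+N\mathcal V(\nu_0)
\le\frac{\sL b^{-1/6}N^{1/3}+C\kappa\mathcal E}{\eps}.$
\end{lemma}

\begin{proof}
The set where $\rho=N^{-7/10}$ contributes $O(N^{3/10})$. Its complement,
enlarged by $\kappa\lambda$, lies in $I_0=[\lambda/c_0,2b^{-1/2}]$. So the
first term is controlled by \eqref{bias}.

For $h\le\kappa\lambda$, the density $\rho$ varies by a bounded factor on
intervals of length $2h$. Use \eqref{sw} with the Lebesgue averages over
$[r,r+h]$ and $[r-h,r]$. Apply \eqref{BL} and \eqref{Jm}, multiply by $\rho(r)$
and integrate. The terms containing $d$ are absorbed by Young's inequality.
Since $Q(r+h)-Q(r-h)\le2h+\sum_\pm|Q(r\pm h)-(r\pm h)|$, and
$\int\sfc^2d\nu_0\le1/(N\eps\lambda^2)$ by \eqref{therm}, we obtain
$$
\mathcal V(\nu_0)\le C\Bigl(\frac{\mathcal I}{N\eps h}+b^{-1/2}h^2
+\frac{\kappa\mathcal E}{N\eps}+\frac1{N\eps\lambda^2}+N^{-7/10}\Bigr),
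\qquad\mathcal I=\int_{I_0}\frac{dQ}\gamma .
$$
Clearly $\mathcal I\le1/\lambda$. Also, \eqref{obst}, integration by parts and
\eqref{bias} give
$$
\mathcal I\le\frac C\kappa\int_{\lambda/c_0}^{4b^{-1/2}}\frac{Q(r)}{r^2}\,dr
\le\frac C\kappa\Bigl(\log N
+\Bigl(\frac{\mathcal E}{N\eps\lambda^3}\Bigr)^{1/2}\Bigr)\le\sL\eps^{-1/2}.
$$
Take $h=\min\{\kappa\lambda,(\mathcal Ib^{1/2}/(N\eps))^{1/3}\}$. The first two
terms are then at most
$\sL\eps^{-1}(b^{-1/6}N^{-2/3}+N^{-1}\lambda^{-2})$. Since
$\lambda^{-2}=N^{2/7}$, the lemma follows when $a$ is small.
\end{proof}

\subsection{Conclusion}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
The lower bound is Guerra's \cite{G}. For the upper bound, integrate
Lemma~\ref{basic}$(iii)$ along minimizers. The range $\eps\le N^{-2}$
contributes $O(1)$. By \eqref{bias}, the added fields contribute at most
$CNB\eta\le N^{3/10}$. Since $Q(r)=r$ on $\supp\nu_1$ and
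$\int_0^{1/b}\eps^{-2/3}d\eps=3b^{-1/3}$, Lemmas~\ref{nu1} and~\ref{nu0} give
$$
NP-F(\lambda)\le U(0)-U(1)\le\sL b^{-1/6}N^{1/3}+C\kappa\,\mathcal E\log N .
$$
As $\kappa\log N\to0$, it follows that $\mathcal E\le\sL b^{-1/6}N^{1/3}$. By
(K5), (K4) and Lemma~\ref{scalar}$(ii)$,
$$
\e F\ge2F(\lambda)-F(2\lambda)\ge NP-2\mathcal E-CN\lambda^5 .
$$
Finally $N\lambda^5=N^{2/7}$, $P\ge GS$ and $\e L_N\ge\e F-\log2$. The theorem
follows with $c_*=a/7$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm2}]
The derivative of $F(s)$ at $0$ is $\Var(F)/2$. By (K5), (K4),
Lemma~\ref{scalar}$(ii)$ and Theorem~\ref{thm1},
$$
\frac{\Var(F)}2\le\frac{F(s)-\e F}s\le\frac{C(N^{1/3-c_*}+Ns^5)}s .
$$
Take $s^5=N^{-2/3-c_*}$, and recall that $F-L_N$ has bounded variance.
\end{proof}

\appendix
\setcounter{secnumdepth}{0}
\section{Appendix}

We prove Lemmas~\ref{scalar} and~\ref{basic}. Most of the second lemma is
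contained in \cite{AL} for the interpolation without the added fields. The
identities below may be checked for step profiles, where the equations are
solved by the Cole--Hopf transform, and extended by approximation.

\begin{proof}[\bf Proof of Lemma \ref{scalar}]
Along the diffusion, $u'$ is a martingale bounded by one with
$d\la u'\ra=u''^2dr$, and $u''\ge0$ has drift $-\gamma u''^2$. Starting the
diffusion at $(r,z)$, we get $u''(r,z)\le\e u''(s,z_s)+\gamma(s)$ for $s>r$.
Averaging over $s\in[r,r']$ gives
\begin{equation}\label{upp}
0\le u''(r,\cdot)\le\gamma(r')+(r'-r)^{-1/2}.
\end{equation}
All profiles in this proof are bounded on $[0,3/4]$, by (K3). By interior
parabolic regularity, the spatial derivatives of $u$ of each positive order are
bounded on $[0,1/2]$, uniformly in $\beta$.

$(i)$ Differentiating (K2) twice gives $\e u''^2=1$ and
$\e u'''^2=2\gamma_*\,\e u''^3$ on $[0,1/2]$. In particular $\e u''^3\ge1$. By
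It\^o's formula $\gamma_*$ is Lipschitz there, and by a second application its
derivative is Lipschitz. By (K3) the derivative at $0$ is at least $c_0$.

For the other parts, let $\gamma_v=\gamma_*+v(\gamma'-\gamma_*)$, where
$\gamma'$ is the profile in question, and let $u_v$ be its solution. The first
variation formula gives
\begin{equation}\label{fv}
\mathcal P(\gamma')-P=\frac12\int_0^1\!\!\int_0^1(\gamma'-\gamma_*)(r)
\bigl(\Gamma_{\gamma_v}(r)-r\bigr)\,dr\,dv .
\end{equation}

$(ii)$ Here $0\le\gamma'-\gamma_*\le s$, and this difference vanishes beyond
$s/c_0$. Its integral is thus $O(s^2)$. By the maximum principle and Gronwall's
inequality, $u_v'$, $u_v''$ and the diffusion differ by $O(s^2)$ from those for
$\gamma_*$ on $[0,s/c_0]$. So $d\Gamma_{\gamma_v}/dr=\e u_v''^2=1+O(s^2)$ there.
As $\Gamma_{\gamma_v}(0)=0$, the right side of \eqref{fv} is $O(s^5)$.

$(iii)$ Here $0\le\gamma'-\gamma_*\le2\lambda$, and this difference vanishes on
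$[q_\beta,1]$. Hence $|u_v-u_0|\le\lambda$. By \eqref{upp} and (K3) the second
derivatives are at most $C/(1-r)$, so $|u_v'-u_0'|\le C\sqrt{\lambda/(1-r)}$.
By Girsanov's theorem, the relative entropy between the two diffusions on
$[0,r]$ is at most $C\lambda/(1-r)^2$. With Pinsker's inequality and (K2),
$|\Gamma_{\gamma_v}(r)-r|\le\min\{1,C\sqrt\lambda/(1-r)\}$ on $[0,q_\beta]$. So
\eqref{fv} is $O(\lambda^{3/2}\log(1/\lambda))$.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{basic}]
$(i)$ Summing \eqref{dens} over $\sigma$ gives
$\exp(\lambda\Phi(0)-\lambda\mathcal F+\int\gamma^\sharp d\Phi)$. By
\eqref{PDE} this is the Girsanov density of the stated drift, after the tilt at
time $0$. It\^o's formula shows that $dx=\sqrt\eps A\,d\mathsf B$ and that $A$
has drift $-\eps\gamma^\sharp A^2$. At the final time $x$ is the Gibbs mean and
$A=\beta\sC$. Hence, in true time,
$$
\sC(r)=\e\Bigl(\sC(1+\eta)+\eps\int_r^{1+\eta}A^2ds\Bigm|\mathcal H_r\Bigr),\quad
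A(r)=\e\Bigl(\beta\sC(1+\eta)+\eps\int_r^{1+\eta}\gamma^\sharp A^2ds\Bigm|\mathcal H_r\Bigr).
$$
So $0\preceq\gamma\sC\preceq A$, which gives the first part of \eqref{therm}.
Taking traces and integrating by parts gives the second.

$(ii)$ Let $\mathsf H(r)$ be the Hessian of $\Phi(r)$ in all the Gaussian
variables. By \eqref{dens}, their law given $\sigma$ is log-concave, and the
Hessian of its potential dominates $\int\mathsf H\,d\mu$. The gradient of
$\Lambda(r)$ is $\mathsf H(r)v(r)/N$, where the vector $v(r)$ moves $X(r)$ by
$\sigma-x(r)$ and does not move $W$. The Brascamp--Lieb inequality \cite{BrL}
and the Cauchy--Schwarz inequality bound the conditional variance of
$\int\Lambda\,d\mu$ by the conditional expectation of
$N^{-2}\int v\cdot\mathsf Hv\,d\mu$. By gauge symmetry the conditional mean
does not depend on $\sigma$. Finally,
$\e\,v\cdot\mathsf Hv=\e\tr(A\sC)\le\e\tr A^2/\gamma=NQ'/(\eps\gamma)$.

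$(iii)$ Let $R_r$ be the overlap of two copies of $\sigma$ that are independent
given $\mathcal H_r$. By Gaussian integration by parts, the factor $\sqrt t$ in
\eqref{PDE} contributes $\frac N4(\beta-\int\e R_r^2\,d\nu)$ to
$\partial_t\mathcal F$. The derivative of $\mathcal F$ with respect to the
variance of the field added at time $r$ is $N\chi(r)/2$, where
\begin{equation}\label{chi}
\chi(r)=\frac{\e\tr A(r)}N+\gamma(r)Q(r)=\beta-\int_{(r,1]}Q\,d\nu
=\gamma(r)+\int_{(r,1]}(1-Q)\,d\nu .
\end{equation}
The same formula gives values $\chi_\lambda,\chi_B\in[0,B+\int(1-Q)d\nu]$ for
the two added fields. Since
$\int_0^1\chi\,dr=\beta-\int rQ\,d\nu$ and
$2\int_0^1r\gamma\,dr=\beta-\int r^2d\nu$,
$$
-\partial_t\mathcal G_t(\gamma)=\frac N4\int\e(R_r-r)^2d\nu
+\frac{N\eta}2(\chi_\lambda+\chi_B).
$$
It remains to note that $\e R_r=Q(r)$ and
$$
\Var R_r=\Var\frac{|x|^2}N+\frac{2\,\e\,x\cdot\sC x}{N^2}+\sfc^2
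\le4\Var\Lambda+\sfc^2 .
$$

$(iv)$ In the stochastic control representation of the solution for $\gamma'$
(see \cite{AC2}), use the control $x(\cdot)$, which is optimal for $\gamma$.
The terminal function is convex and $x$ is a martingale. With Jensen's
inequality at time $0$, this shows that $\mathcal F$ increases by at least
$\frac{\eps N}2\int_0^{1+\eta}(\gamma'^\sharp-\gamma^\sharp)Q\,dr$, in true
time. Each level set $\{\gamma'^\sharp>v\}$ is a terminal interval of
$[0,1+\eta]$, at least as long as $\{\gamma'>v\}$. Since $Q$ is nonnegative and
nondecreasing, $\int_0^{1+\eta}\gamma'^\sharp Q\ge\int_0^1\gamma'Q$, where the
last integral follows our convention. Also
$\int_0^{1+\eta}\gamma^\sharp Q\le\int_0^1\gamma Q+B\eta$. This proves
\eqref{conv}.

Now let $\gamma$ be strictly increasing and
$\gamma_v=\gamma+v(\gamma'-\gamma)$. As $v\downarrow0$, the plateau moves by
$o(1)$, across points where $\gamma$ is within $O(v)$ of $B$. Ignoring this
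displacement changes $\gamma_v^\sharp$ by $o(v)$ in $L^1$. So the derivative of
$\mathcal F$ is the usual first variation
$\frac{\eps N}2\int_0^1(\gamma'-\gamma)Q\,dr$.

$(v)$ By $(iii)$ it suffices to take $t=0$, when the spins are independent.
Turn the added fields on gradually. By \eqref{chi}, $\chi_\lambda$ and $\chi_B$
are at most $\chi(1/4)+B$, and $\chi(1/4)\le C$ by \eqref{upp}.
\end{proof}

\end{document}
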